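\documentclass[12pt,a4paper]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}

\begin{center}
{\Large Deterministic Strategy-proof Combinatorial Auctions\\[4pt] without a Dominant Bidder}\bigskip

\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\noindent {\small \underline{Abstract}: It is open whether a deterministic strategy-proof auction of $m$ items, using polynomial communication, can approximate the optimal welfare of subadditive bidders polynomially better than $\sqrt{m}$.
We show that it can whenever no bidder is dominant.
If no bidder's value exceeds an inverse polylogarithmic share of the optimal welfare, our auction loses only a polylogarithmic factor.
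The auction partitions the bidders into blocks and lets outsiders decide which items each block may buy.
It follows that one fair coin suffices for a polylogarithmic approximation at all profiles.

\textsc{Keywords:} Combinatorial auctions; Strategy-proofness; Derandomization.\\
\textsc{JEL Classification Numbers:} D44, D82.}
\end{quote}

\section{Introduction}

We construct a deterministic strategy-proof auction for $m$ heterogeneous items and $n$ bidders with subadditive valuations.
It uses polynomial communication and one copy of each item.
Whenever no bidder is dominant, it achieves the optimal welfare up to a factor that is polylogarithmic in $m$ and $n$.
To our knowledge, the best factor previously available to a deterministic auction, with or without this assumption, is of order $\sqrt{m/\log m}$.

The Vickrey--Clarke--Groves mechanism is strategy-proof and efficient, but it needs exponentially many bits of communication.
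If incentives are ignored, polynomially many bits yield half of the optimal welfare (Feige (2009)).
If incentives matter and the seller may randomize, the loss is still small.
For deterministic auctions, Dobzinski, Nisan and Schapira (2010) obtain the factor $O(\sqrt m)$, and Qiu and Weinberg (2024) improve it to $O(\sqrt{m/\log m})$.
Both auctions maximize welfare over a fixed set of allocations, and Qiu and Weinberg (2024) show that no auction of this kind with polynomial communication beats $\Omega(\sqrt m/\log m)$.
Whether other deterministic auctions do substantially better is a central open problem in algorithmic mechanism design; Qiu (2026) gives a recent account.

A large literature surrounds this problem.
For randomized auctions, see Dobzinski, Nisan and Schapira (2012), Dobzinski (2007), Assadi, Kesselheim and Singla (2021), and Rubinstein and Singla (2026), who reach $O(\log\log m)$ on the subclass of XOS valuations.
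For deterministic auctions with several copies of each item, see Bartal, Gonen and Nisan (2003).
For impossibility results, see Dobzinski (2011) on value queries, Assadi, Khandeparkar, Saxena and Weinberg (2020) on two bidders, and Dobzinski, Ron and Vondr\'ak (2022) and Qiu (2026) on dominant strategies when all messages are public.

Randomized auctions use their coins for two purposes.
One is to decide whether to sell everything to a single bidder.
The other is to choose prices that the profile of valuations cannot be tailored against, typically by sacrificing a random sample of the bidders and guessing a price level.
We show that coins are not needed for the second purpose.

Our construction resembles the way in which Arribillaga, Mass\'o and Neme (2024), extending Li (2017), divide an agent's uncertainty.
They partition the agents.
An agent holds fixed what the members of its own subset do, and guards against the worst that the remaining agents may do.
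Theirs is a criterion for evaluating a game, while ours is a rule for building one.
A bidder's budget set takes as given the purchases of the earlier members of its block.
Towards the other blocks it is built for the worst case: no other block can obtain the items reserved for the bidder's block, however it reacts to the bidder's messages.
Every block can then serve as a sample for the others without being sacrificed.
Our partition is computed from the bidders' answers, and our game has dominant strategies, which is their notion for the coarsest partition.

We obtain the following results.
Propositions \ref{labels} and \ref{colorings} provide a deterministic substitute for random sampling.
Each of a few blocks turns its own preferences into a label, and each label describes a coloring of the items.
For at least one block, the colorings of all the others behave as if they were random.
Theorem \ref{main} applies this to combinatorial auctions and gives the approximation announced above.
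Theorem \ref{coin} deduces that a fair lottery over just two deterministic auctions is a polylogarithmic approximation at every profile.

Several ingredients have antecedents.
Aggarwal et al.\ (2011) derandomize auctions for digital goods through hat-guessing puzzles, at an additive loss that depends on the highest bid.
Letting outsiders decide the fate of a group is standard in impartial selection (Alon, Fischer, Procaccia and Tennenholtz (2011), Holzman and Moulin (2013)).
Proposition \ref{labels} amounts to a digraph without short cycles in which every small set has a common in-neighbor.
The existence of such digraphs is due to Anbalagan et al.\ (2015), following Erd\H{o}s (1963); we give a direct construction, in the spirit of Linial (1992), because we need short labels.
Proposition \ref{colorings} uses the usual counting argument for samplers (see Zuckerman (1997)).
The analysis of posted prices through supported bundles follows Dobzinski (2007).

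We do not settle the whole problem.
Our deterministic auction is strategy-proof at every profile, but it has no welfare guarantee when some bidder is dominant.
In that case the best deterministic factor remains $O(\sqrt{m/\log m})$.
Our results concern communication, not running time, and we have not tried to optimize the exponents of the logarithms.

Section 2 sets up the model.
Section 3 describes sales with respect to a partition and proves the two general results.
Section 4 defines the auction and proves the two theorems.
One lemma is proved in the Appendix.

\section{Preliminaries}

\subsection{Basic notation and definitions}

A seller has a set $M$ of $m\geq 2$ items and faces the bidders $N=\{1,\dots,n\}$.
We take $n=2^D$ with $D\geq 1$.
This is without loss of generality, since the seller can add bidders with zero valuations and answer on their behalf.

Bidder $i$ has a \emph{valuation} $v_i:2^M\rightarrow\{0,1,\dots,2^b-1\}$ with $v_i(\emptyset)=0$.
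Valuations are monotone and \emph{subadditive}; that is, $v_i(S\cup T)\leq v_i(S)+v_i(T)$ for all $S,T\subseteq M$.
This class contains the XOS, submodular and gross substitutes valuations.
A bidder who receives $S$ and pays $p$ has utility $v_i(S)-p$.

An \emph{allocation} is a list $(S_i)_{i\in N}$ of pairwise disjoint sets of items, and its \emph{welfare} is $\sum_i v_i(S_i)$.
Fix a profile of valuations.
For $Y\subseteq N$, let $\OPT(Y)$ be the largest welfare of an allocation that gives items only to members of $Y$.
Write
\[
\OPT=\OPT(N)\qquad\text{and}\qquad L=\max_{i\in N}v_i(M).
\]
Observe that $\OPT(Y\cup Y')\leq \OPT(Y)+\OPT(Y')$.

\begin{definition}
A profile has \emph{no $\Lambda$-dominant bidder} if $L\leq \OPT/\Lambda$.
\end{definition}

\begin{definition}
Let $\theta>0$.
A set $T\subseteq M$ is \emph{$\theta$-supported} for $i$ if $v_i(T')\geq\theta|T'|$ for all $T'\subseteq T$.
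\end{definition}

Subsets of a $\theta$-supported set are $\theta$-supported, and a $\theta$-supported set is $\theta'$-supported for all $\theta'<\theta$.

\subsection{Extensive game forms}

An \emph{auction} is a finite extensive game form without chance moves.
The seller puts questions to the bidders and, at the end, selects an allocation and payments as a function of the answers.
Channels are private: a bidder observes, and remembers, only the questions it is asked and the answers it gives.
A \emph{strategy} selects an answer after each sequence of such observations.
The \emph{communication} of an auction is the largest total number of bits in the questions and answers along a play.

An auction comes with a truth-telling strategy for each bidder and each valuation.
It is \emph{strategy-proof} if truth-telling is a dominant strategy; namely, it maximizes the bidder's utility against all strategies of the others, truthful or not.
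In particular, truth-telling is then an ex-post equilibrium, which is what the open problem asks for.
Welfare is always evaluated under truth-telling.

\section{Selling with respect to a partition}

\subsection{Definition and example}

We shall group bidders into disjoint \emph{blocks} and reserve for each block a set of items, called its \emph{range}.

\begin{definition}
Let $B\subseteq N$ be a block and let $R\subseteq M$ be a range with a non-negative price on each item.
In the \emph{sale of $R$ to $B$}, the members of $B$ are approached in increasing order.
Each is shown the items of $R$ not yet picked, with their prices, and picks a subset of them.
The truthful pick maximizes value minus price.
\end{definition}

\begin{lemma}\label{sale}
Let $(T_i)_{i\in B}$ be pairwise disjoint, with $T_i$ being $\theta$-supported for $i$.
Suppose that every item of $A'\subseteq\bigcup_{i\in B}T_i$ belongs to $R$ and has price $\theta/2$.
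Then the total value of the truthful picks is at least $\theta|A'|/2$.
\end{lemma}

\noindent\textbf{Proof.}
Let $P$ be the set of all picked items.
Bidder $i$ could have picked $(T_i\cap A')\setminus P$, so its value minus price is at least $(\theta/2)|(T_i\cap A')\setminus P|$.
The prices of the picked items add up to at least $(\theta/2)|A'\cap P|$.
Adding these bounds gives the result.\hfill$\blacksquare$\medskip

Lemma \ref{sale} would be enough if ranges and prices were drawn at random.
Example 1 shows how the blocks may draw them for one another.\medskip

\noindent\textbf{Example 1.}
There are three blocks, $B_1$, $B_2$ and $B_3$, and each announces a coloring of the items with the colors $1$, $2$ and $3$.
The range of $B_u$ consists of the items to which both of the other blocks give the color $u$.
No block has any influence on its own range.
The ranges are disjoint whatever is announced: an item in the ranges of both $B_1$ and $B_2$ would have received two colors from $B_3$.

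With random colorings, each block would find in its range about one ninth of the items it wants.
Here the colorings are functions of the valuations.
Once those of $B_2$ and $B_3$ are fixed, $B_1$ may well want only items outside its range.
But the valuations of $B_1$ also determine its coloring, and hence the other two ranges.
We shall choose the colorings so that the three blocks cannot all be unlucky at once.

Two blocks would not do.
Suppose that the range of each depends only on the other, and that the two ranges are always disjoint.
Then the set of items ever offered to $B_1$ is disjoint from the set of items ever offered to $B_2$.
If each block wants exactly the items it is never offered, the welfare is zero.\hfill$\square$

\subsection{Two general results}

Suppose that each block has a short list of labels that would be bad for it, and announces a label that depends on this list.
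Proposition \ref{labels} ensures that, among six blocks, some block sees no label from its list.

\begin{proposition}\label{labels}
Let $\ell\geq1$.
There are a set $\Omega$ of labels, with $\ln|\Omega|\leq 6\ell^5\ln(6\ell^6+2)$, and a map $\varphi$ from the subsets of $\Omega$ of size at most $\ell$ to $\Omega$, with the following property.
For any six such subsets $\mathcal L_1,\dots,\mathcal L_6$, some $\mathcal L_u$ contains none of the labels $\varphi(\mathcal L_1),\dots,\varphi(\mathcal L_6)$.
\end{proposition}

\noindent\textbf{Proof.}
Let $Q=6\ell^6+1$.
A label $\lambda$ is a tuple $(c_0(\lambda),\dots,c_5(\lambda))$ of subsets of $\{1,\dots,Q\}$ with $|c_t(\lambda)|\leq\ell^t$.
There are at most $(Q+1)^{6\ell^5}$ labels.
Given a set $\mathcal L$ of at most $\ell$ labels, define
\[
C_t(\mathcal L)=\bigcup_{\lambda\in\mathcal L}c_{t-1}(\lambda)\qquad\text{for }t=1,\dots,6.
\]
Since $|C_t(\mathcal L)|\leq\ell^t$, some element of $\{1,\dots,Q\}$ lies in none of these six sets.
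Let $z(\mathcal L)$ be the smallest one, and put
\[
\varphi(\mathcal L)=\big(\{z(\mathcal L)\},C_1(\mathcal L),\dots,C_5(\mathcal L)\big).
\]

Suppose that the property fails, so each of the six sets contains the label of one of them.
Following these inclusions we find a cycle.
After renumbering, there is $r\leq6$ such that $\varphi(\mathcal L_{u+1})\in\mathcal L_u$ for all $u<r$ and $\varphi(\mathcal L_1)\in\mathcal L_r$.
The last relation gives $z(\mathcal L_1)\in C_1(\mathcal L_r)$.
For $u\geq 2$ and $t\leq5$ we have $C_t(\mathcal L_u)=c_t(\varphi(\mathcal L_u))\subseteq C_{t+1}(\mathcal L_{u-1})$.
Applying this $r-1$ times gives $z(\mathcal L_1)\in C_r(\mathcal L_1)$, contrary to the definition of $z(\mathcal L_1)$.\hfill$\blacksquare$\medskip

We now attach a coloring to each label, in such a way that every large set of items has a short list of bad labels.

\begin{proposition}\label{colorings}
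Let $\mathcal C$ be a set of $q\geq2$ colors.
There are an integer $s_0\geq 16q^4$ with $s_0=O(q^{24}\log^5m\,\log(q\log m))$, a finite set $\Omega$, colorings $\chi_\lambda:M\rightarrow\mathcal C$ for $\lambda\in\Omega$, and a label $\lambda(A)\in\Omega$ for each $A\subseteq M$ with $|A|\geq s_0$, such that the following holds.
Among any six such sets $A_1,\dots,A_6$ there is one, $A_u$, for which
\begin{equation}\label{typical}
\big|\{x\in A_u\mid\chi_\lambda(x)=\gamma\text{ for all }\lambda\in\Sigma\}\big|\geq\frac{|A_u|}{2q^4}
\end{equation}
for every color $\gamma$ and every $\Sigma\subseteq\{\lambda(A_1),\dots,\lambda(A_6)\}$ with $1\leq|\Sigma|\leq4$.
\end{proposition}

\noindent\textbf{Proof.}
Let $\ell=128q^4\lceil\ln m\rceil$, take $\Omega$ and $\varphi$ from Proposition \ref{labels}, and set
\[
s_0=\big\lceil16q^4\ln(q|\Omega|^4)\big\rceil.
\]
Then $s_0\geq 16q^4$ and $s_0=O(q^4\ell^5\log\ell)$, as claimed.
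Call a set $\Sigma$ of one to four labels \emph{bad for $A$} if, for some color $\gamma$, fewer than $|A|/(2q^4)$ items of $A$ receive the color $\gamma$ from all the labels in $\Sigma$.

Draw all the colors $\chi_\lambda(x)$ independently and uniformly, and fix $A$ with $|A|=s\geq s_0$.
For given $\Sigma$ and $\gamma$, the number of items in question is binomial with mean at least $s/q^4$.
By the Chernoff bound, $\Sigma$ is bad for $A$ with probability at most $qe^{-s/(8q^4)}$.
These events are independent for pairwise disjoint sets $\Sigma$, and there are at most $|\Omega|^4$ sets $\Sigma$.
Hence the probability that $\ell/4$ pairwise disjoint sets are all bad for $A$ is at most
\[
\big(|\Omega|^4q\,e^{-s/(8q^4)}\big)^{\ell/4}\leq\big(e^{-s/(16q^4)}\big)^{\ell/4}\leq m^{-2s}.
\]
There are at most $m^s$ sets $A$ of size $s$, and $\sum_{s\geq2}m^{-s}<1$.
We can therefore fix colorings for which no $A$ with $|A|\geq s_0$ has $\ell/4$ pairwise disjoint bad sets.

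For each such $A$, fix a maximal family of pairwise disjoint bad sets, and let $\mathcal L(A)$ be their union.
Then $|\mathcal L(A)|\leq\ell$, and every set that is bad for $A$ meets $\mathcal L(A)$.
Define $\lambda(A)=\varphi(\mathcal L(A))$.
By Proposition \ref{labels}, some $\mathcal L(A_u)$ contains none of $\lambda(A_1),\dots,\lambda(A_6)$.
No set $\Sigma$ of one to four of these labels is then bad for $A_u$, which is (\ref{typical}).\hfill$\blacksquare$

\section{A deterministic auction for subadditive bidders}

A partition fixed in advance is of no use, because all the welfare may come from one of its blocks.
The blocks must be found from the bidders' answers.
Yet a bidder must not be able to move itself to a better block, or to influence which labels determine its range.
The first subsection prepares a way of doing this, the second defines the auction, and the third analyzes it.

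\subsection{Landmarks: Preliminaries}

Table 1 lists the parameters.
They depend only on $m$ and $n$.

\begin{center}
\textsc{Table 1: Parameters of the Auction}\smallskip

\begin{tabular}{lll}
\hline\hline
{\small Name} & {\small Definition} & {\small Order}\\ \hline
{\small Depth} & $D=\log_2n$ & $O(\log mn)$\\
{\small Number of price levels} & $E=\lceil\log_2m\rceil+1$ & $O(\log mn)$\\
{\small Ratio between scales} & $\Gamma=10(D+2)^2(E+1)$ & $O(\log^3mn)$\\
{\small Number of colors} & $q=3(D+2)^3E$ & $O(\log^4mn)$\\
{\small Smallest size} & $s_0$, from Proposition \ref{colorings} & $O(\log^{102}mn)$\\
{\small Approximation factor} & $\rho=4q^4\Gamma^3$ & $O(\log^{25}mn)$\\
{\small Dominance threshold} & $\Lambda=s_0\Gamma^4$ & $O(\log^{114}mn)$\\ \hline
\end{tabular}
\end{center}

A \emph{slot} is an element of $\{0,1,2\}\times\{0,\dots,(D+2)^3-1\}$, and a \emph{level} is an element $e$ of $\{0,\dots,E-1\}$.
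A color is a pair consisting of a slot and a level.
We fix colorings and labels for these $q$ colors as in Proposition \ref{colorings}.
Let $s_e=2^es_0$ and, for each integer $j$, let $\tau_j=\Gamma^j$.
We call $j\geq 0$ a \emph{scale}, and write $\bar\jmath$ for the smallest scale with $\tau_{\bar\jmath}\geq n2^b$.

The seller gathers information through \emph{runs}.
There is one run $(a,j,e)$ for each bidder $a$, scale $j\leq\bar\jmath$ and level $e$.
In it, bidders $a,a+1,\dots,n$ are approached in this order.
Each is told $(a,j,e)$ and the set of items not yet named in the run, and names a subset of this set.
The truthful answer is a largest subset that is $(\tau_j/s_e)$-supported.
Here and in sales, ties are broken by a fixed rule.

\begin{definition}\label{heavy}
An interval of bidders $\{a,\dots,a'\}$ is \emph{$j$-heavy} if, in some run $(a,j',e)$ with $j'\geq j$, its members name at least $s_e$ items in total.
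Its \emph{$j$-certificate} is the pair $(e,A)$, where $(j',e)$ is the lexicographically first such pair and $A$ is the set of items its members name in that run.
\end{definition}

Under truth-telling, a $j$-heavy interval $Y$ has $\OPT(Y)\geq\tau_j$.

We arrange the bidders in a complete binary tree.
A \emph{node} is an interval of the form $\{u2^d+1,\dots,(u+1)2^d\}\subseteq N$.
The two halves of a node with $d\geq1$ are its left and right \emph{children}.
Any two nodes are nested or disjoint.

\begin{definition}\label{landmark}
A node is \emph{$j$-loaded} if it contains a $j$-heavy interval.
It is a \emph{$j$-fork} if both of its children are $j$-loaded.
It is a \emph{$j$-landmark} if it is a $j$-fork that strictly contains no other $j$-fork.
\end{definition}

These notions are local: they depend only on the status of the intervals inside the node.
The $j$-landmarks are pairwise disjoint, so they are ordered from left to right.
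Let $k_j$ be their number, and let $k_j(I)$ be the number of those that are disjoint from a node $I$.
If $r\geq j$, every $r$-fork is a $j$-fork, and so every $r$-landmark contains a $j$-landmark.
Hence $k_j$ and $k_j(I)$ are non-increasing in $j$.

Every $j$-landmark $J$ has a \emph{label}, defined as follows.
Take the leftmost minimal $j$-loaded node inside the right child of $J$, and the lexicographically first $j$-heavy interval $Y(J,j)$ inside that node.
If $(e,A)$ is the $j$-certificate of $Y(J,j)$, the label is $\lambda(A)$.
It depends only on the intervals inside $J$ and their certificates.

\begin{lemma}\label{count}
For arbitrary answers, a node that contains exactly $k$ $j$-landmarks contains at most $(k+1)(D+1)^2$ $j$-loaded nodes.
\end{lemma}

\noindent\textbf{Proof.}
If there are $j$-loaded nodes inside the given node, they form a rooted subtree whose branching points are the $j$-forks.
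Every $j$-fork contains a $j$-landmark, and every $j$-landmark lies in at most $D$ $j$-forks.
The subtree thus has at most $kD$ branching points, at most $kD+1$ leaves, and at most $(kD+1)(D+1)$ nodes.\hfill$\blacksquare$\medskip

The next lemma says that welfare produces landmarks when bidders are small.
It is the only place where subadditivity is used, and we prove it in the Appendix.

\begin{lemma}\label{growth}
Assume truth-telling, and let $0\leq j\leq\bar\jmath$ satisfy $L\leq\tau_j/s_0$.
Then every node $U$ with $\OPT(U)\geq\tau_{j+1}$ contains at least four $j$-landmarks.
\end{lemma}

\subsection{The auction}

The auction has five steps.
Bidders are questioned only in Steps 1 and 4.

\begin{itemize}
\item \underline{Step 1} (runs):
The seller carries out all the runs in a fixed order in which $a$ decreases.
Those starting at $n$ come first, and those starting at $1$ come last.

\item \underline{Step 2} (blocks):
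For $j\geq1$, call a node a \emph{$j$-container} if it is a right child whose left sibling is $j$-loaded.
The block $B(I,j)$ consists of the bidders $i$ for which $I$ is the smallest $j$-container that contains $i$.
It is \emph{open} if at least four $(j-1)$-landmarks and at most two $j$-landmarks lie to the left of $I$.
Its slot is the pair formed by $j \bmod 3$ and the number of $j$-loaded nodes that lie to the left of $I$.\footnote{A node lies to the left of $I$ if all of its members precede all the members of $I$.}

\item \underline{Step 3} (ranges):
An open block $B(I,j)$ \emph{consults} every scale $r$ with
\[
k_r(I)\geq3\qquad\text{and}\qquad k_{r+1}(I)\leq3.
\]
For each consulted scale $r$, the first two $r$-landmarks disjoint from $I$ are \emph{judges} of the block.
Let $\Sigma$ be the set of labels of its judges, and let $\sigma$ be its slot.
If $\Sigma$ is empty, so is the range of the block.
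Otherwise, an item $x$ is in the range if there is a level $e$ such that $\chi_\lambda(x)=(\sigma,e)$ for all $\lambda\in\Sigma$.
The price of $x$ is then $\tau_j/(2s_e)$.

\item \underline{Step 4} (sales):
Bidders $1,\dots,n$ are approached in this order.
A member of an open block takes its turn in the sale of the block's range to the block.
Any other bidder is shown the empty set.

\item \underline{Step 5} (delivery):
A member $i$ of an open block $B(I,j)$ is \emph{served} if

(S1) every $j$-fork contained in $I$ contains $i$, and

(S2) at most two $(j+2)$-landmarks do not contain $i$.

A served bidder receives its pick and pays its price.
Any other bidder receives nothing and pays nothing, and the items it picked are not offered again within its block.
\end{itemize}

Step 3 is the rule of Example 1, applied to the first three landmarks.
A block may consult more than one scale because its own members could affect which scale is the relevant one.
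Conditions (S1) and (S2) ensure that any two blocks with served members still have a judge in common.
We first check that the steps are well defined.

\begin{lemma}\label{blocks}
For arbitrary answers, the following statements hold.\newline
\emph{(i)} Every bidder belongs to at most one open block.\newline
\emph{(ii)} If $B(I,j)$ is open, fewer than $(D+2)^3$ $j$-loaded nodes lie to the left of $I$.\newline
\emph{(iii)} Open blocks $B(I,j)$ and $B(I',j)$ with $I\neq I'$ have different slots.
\end{lemma}

\noindent\textbf{Proof.}
(i) At each scale a bidder is in at most one block.
Suppose that $i\in B(I,j)\cap B(I',j')$ with $j<j'$.
A $j'$-container is a $j$-container, so $I\subseteq I'$.
If $B(I',j')$ is open, four $(j'-1)$-landmarks lie to the left of $I'$, and hence of $I$.
Each contains a $j$-landmark, so $B(I,j)$ is not open.

(ii) The bidders to the left of $I$ split into at most $D$ maximal nodes, which together contain at most two $j$-landmarks.
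By Lemma \ref{count}, they contain at most $(D+2)(D+1)^2$ $j$-loaded nodes.

(iii) Distinct right children have distinct first members, so suppose that $I$ starts before $I'$.
Every node to the left of $I$ is to the left of $I'$.
The left sibling of $I'$ is $j$-loaded and lies to the left of $I'$.
It does not lie to the left of $I$, because it ends immediately before $I'$ starts.\hfill$\blacksquare$

\subsection{Incentives and welfare}

\begin{theorem}\label{main}
The auction of Subsection 4.2 is deterministic and strategy-proof, and its communication is polynomial in $m$, $n$ and $b$.
Payments and truthful utilities are non-negative.
At every profile of subadditive valuations with no $\Lambda$-dominant bidder, its welfare is at least $\OPT/\rho$.
Here $\rho=O(\log^{25}mn)$ and $\Lambda=O(\log^{114}mn)$.
\end{theorem}

\noindent\textbf{Proof.}
There are $nE(\bar\jmath+1)$ runs with at most $n$ questions each, and $n$ further questions in Step 4.
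Since $\bar\jmath\leq b+D$, the communication is polynomial.
Prices are non-negative and a bidder may pick the empty set, so payments and truthful utilities are non-negative.
It remains to prove feasibility, strategy-proofness and the bound on welfare.\medskip

\noindent\emph{Feasibility.}
Fix arbitrary answers at which some bidder is served.
This bidder's block is open, so some scale has at least four landmarks.
Let $r^*$ be the largest scale with $k_{r^*}\geq4$.\smallskip

\noindent\textbf{Claim 1.}
Suppose that a member $i$ of $B(I,j)$ is served.
Then:

\noindent(i) for every $r\geq j$, the node $I$ meets at most one $r$-landmark;

\noindent(ii) $j-1\leq r^*\leq j+1$, and the block consults $r^*$;

\noindent(iii) at every scale $r$ that it consults, its two judges are among the first three $r$-landmarks.\smallskip

\noindent\textbf{Proof of Claim 1.}
(i) If $I$ is contained in an $r$-landmark, it meets no other.
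Otherwise, every $r$-landmark that meets $I$ is contained in $I$.
Such a landmark is a $j$-fork, so it contains $i$ by (S1).
At most one $r$-landmark contains $i$.

(ii) Since the block is open, $k_{j-1}\geq k_{j-1}(I)\geq4$.
By (S2), $k_{j+2}\leq3$.
Hence $j-1\leq r^*\leq j+1$.
We have $k_{r^*+1}(I)\leq k_{r^*+1}\leq3$.
If $r^*=j-1$, then $k_{r^*}(I)\geq4$.
If $r^*\geq j$, then $k_{r^*}(I)\geq k_{r^*}-1\geq3$ by (i).
In both cases $r^*$ is consulted.

(iii) A scale $r\leq j-2$ is not consulted, because $k_{r+1}(I)\geq k_{j-1}(I)\geq4$.
For $r=j-1$, the first four $r$-landmarks lie to the left of $I$.
For $r\geq j$, apply (i).\hfill$\square$\smallskip

Two served bidders in the same block pick disjoint sets.
Now take two served bidders in different blocks.
By Claim 1, each of the two blocks has two of the first three $r^*$-landmarks among its judges.
So they have a common judge, whose label we call $\lambda$.
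The two blocks have different slots.
If their scales are equal, this is part (iii) of Lemma \ref{blocks}.
If not, their scales differ modulo $3$, since both lie in $\{r^*-1,r^*,r^*+1\}$.
The coloring $\chi_\lambda$ gives each item only one slot, so the two ranges are disjoint.
Thus the auction always selects an allocation.\medskip

\noindent\emph{Strategy-proofness.}
Fix a bidder $i$ and arbitrary strategies of the other bidders.\smallskip

\noindent\textbf{Claim 2.}
The strategy of $i$ affects neither what the bidders $h<i$ observe and answer in Step 1, nor the status and certificates of the intervals that do not contain $i$.\smallskip

\noindent\textbf{Proof of Claim 2.}
In Step 1, the questions put to a bidder $h$ are determined by the answers of the bidders who precede $h$.
Induction on $h$ gives the first statement, which covers the intervals to the left of $i$.
An interval to the right of $i$ is evaluated in runs that start after $i$.
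All these runs take place before $i$ is asked anything.\hfill$\square$\smallskip

Whether $i$ belongs to a block $B(I,j)$, and whether this block is open, depends only on intervals to the left of $i$.
If $i$ is in no open block, its utility is zero under every strategy.
So suppose that $i$ is in the open block $B(I,j)$.
The slot of this block, the scales it consults, its judges and their labels depend only on intervals disjoint from $I$.
By Claim 2, its range and prices do not depend on the strategy of $i$.

Neither does the set of members of the block who precede $i$.
Each of them observes in Step 1 questions that do not depend on the strategy of $i$.
In Step 4 it observes only the prices and what the earlier members have left of the range.
By induction along the block, the picks of these members do not depend on the strategy of $i$, and so neither does the set shown to $i$.
Finally, (S1) and (S2) can be checked on nodes that do not contain $i$.

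Hence either $i$ is not served whatever it does, or it is served whatever it does and faces the same items at the same prices.
In both cases truth-telling maximizes its utility.\medskip

\noindent\emph{Welfare.}
Assume truth-telling and $L\leq\OPT/\Lambda$.
We may assume that $\OPT>0$, so that $L\geq1$.
Let $j_0$ be the largest integer with $\tau_{j_0+1}\leq\OPT$.
Then $j_0<\bar\jmath$ and
\[
\tau_{j_0-2}=\frac{\tau_{j_0+2}}{\Gamma^4}>\frac{\OPT}{\Gamma^4}\geq s_0L\geq1.
\]
Thus $j_0\geq3$, and Lemma \ref{growth} applies at every scale from $j_0-2$ to $\bar\jmath$.
Applying it to $U=N$ gives $k_{j_0}\geq4$.
Let $t$ be the largest scale with $k_t\geq3$, so that $j_0\leq t\leq\bar\jmath$.
Every $t$-landmark $J$ has $\OPT(J)\geq\tau_t$, and so it contains four $(t-1)$-landmarks.
Therefore
\begin{equation}\label{twelve}
k_{t-1}\geq12.
\end{equation}
Let $\mathcal J$ be the set of the six pairs $(J,j)$ in which $j\in\{t-1,t\}$ and $J$ is one of the first three $j$-landmarks.\smallskip

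\noindent\textbf{Claim 3.}
Let $(J,j)\in\mathcal J$, and let $I$ be the right child of $J$.
Then $B(I,j)$ is open, it contains $Y(J,j)$, and all of its members are served.
It has at least two and at most four judges, and all of them belong to $\mathcal J$.\smallskip

\noindent\textbf{Proof of Claim 3.}
The left child of $J$ is $j$-loaded, so $I$ is a $j$-container.
By Lemma \ref{growth}, this left child contains four $(j-1)$-landmarks.
The $j$-landmarks to the left of $I$ are those that precede $J$, and there are at most two of them.
Hence the block is open.

Let $U\subseteq I$ be the minimal $j$-loaded node used to define $Y(J,j)$.
Suppose that some $i\in U$ lies in a $j$-container $I'\subsetneq I$.
The nodes $I'$ and $U$ are nested.
If $U\subseteq I'$, then $I'$ and its left sibling are both $j$-loaded, so their parent is a $j$-fork inside $I$.
This is impossible because $J$ is a $j$-landmark.
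If $I'\subsetneq U$, the left sibling of $I'$ is a $j$-loaded node strictly inside $U$, contrary to minimality.
Hence $Y(J,j)\subseteq U\subseteq B(I,j)$.

Condition (S1) holds for every member because $I$ contains no $j$-fork.
Condition (S2) holds because $k_{j+2}\leq k_{t+1}\leq2$.
So all members are served, and Claim 1 applies to the block.

The block consults no scale $r>t$, since $k_r(I)\leq k_r\leq2$.
Moreover, $k_{t-1}(I)\geq4$.
For $j=t$ this holds because the block is open, and for $j=t-1$ it follows from (\ref{twelve}) and part (i) of Claim 1.
So the block consults no scale $r\leq t-2$ either.
By part (ii) of Claim 1 it consults at least one scale, and by part (iii) its judges belong to $\mathcal J$.\hfill$\square$\smallskip

Apply Proposition \ref{colorings} to the six sets of items in the certificates of the intervals $Y(J,j)$, for $(J,j)\in\mathcal J$.
It yields a pair $(J,j)$ whose certificate $(e,A)$ satisfies (\ref{typical}).
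Let $B(I,j)$ be the block that Claim 3 associates with this pair.
Let $\sigma$ be its slot and $\Sigma$ the set of labels of its judges.
By Claim 3, $\Sigma$ consists of one to four of the six labels.
Taking $\gamma=(\sigma,e)$ in (\ref{typical}), we find a set $A'\subseteq A$ with
\[
|A'|\geq\frac{|A|}{2q^4}\geq\frac{s_e}{2q^4}
\]
whose items are all in the range of the block at price $\tau_j/(2s_e)$.

The set $A$ is a disjoint union of sets that are $(\tau_j/s_e)$-supported for the members of $Y(J,j)$.
These bidders belong to the block, and every member of the block is served.
By Lemma \ref{sale}, the welfare is at least
\[
\frac{\tau_j}{2s_e}\,|A'|\;\geq\;\frac{\tau_j}{4q^4}\;\geq\;\frac{\tau_{j_0-1}}{4q^4}\;>\;\frac{\OPT}{4q^4\Gamma^3}\;=\;\frac{\OPT}{\rho}.
\]
This completes the proof.\hfill$\blacksquare$\medskip

Since $\Lambda\geq\rho$, the guarantee can also be stated without any assumption on the profile.

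\begin{remark}
At every profile of subadditive valuations, the welfare of the auction is at least $\OPT/\Lambda-L$.
\end{remark}

The term $L$ cannot be dropped for this auction.
If only one bidder has a non-zero valuation, there are no forks and nobody is served.
One coin removes this term.

\begin{theorem}\label{coin}
There are two deterministic strategy-proof auctions with polynomial communication such that, at every profile of subadditive valuations, choosing between them by a fair coin yields expected welfare at least $\OPT/(2\Lambda)$, where $\Lambda=O(\log^{114}mn)$.
\end{theorem}

\noindent\textbf{Proof.}
Take the auction of Theorem \ref{main} and the sealed-bid second-price auction for the bundle $M$, whose welfare is $L$.
If $L>\OPT/\Lambda$, the latter has welfare at least $\OPT/\Lambda$.
Otherwise, the former has welfare at least $\OPT/\rho\geq\OPT/\Lambda$.\hfill$\blacksquare$\medskip

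Thus, up to polylogarithmic factors, the only decision for which randomization may still be needed is whether to sell everything to one bidder.
We do not know whether this last coin can be removed.

\section{Appendix: Proof of Lemma \ref{growth}}

Assume truth-telling, let $0\leq j\leq\bar\jmath$ satisfy $L\leq\tau_j/s_0$, and write $\tau=\tau_j$.
We first show that
\begin{equation}\label{light}
\OPT(Y)\leq(2E+1)\tau\qquad\text{for every interval }Y\text{ that is not }j\text{-heavy}.
\end{equation}
For $\theta>0$, let $H(\theta)$ be the largest total size of pairwise disjoint sets $(T_i)_{i\in Y}$ such that each $T_i$ is $\theta$-supported for $i$.
The function $H$ is non-increasing, it is at most $m$, and it vanishes for $\theta>L$.

Let $(S_i)_{i\in Y}$ attain $\OPT(Y)$, and define
\[
\phi_i(\theta)=\max_{T\subseteq S_i}\big(v_i(T)-\theta|T|\big).
\]
Let $T_i(\theta)$ be a maximizer.
For $T'\subseteq T_i(\theta)$, subadditivity and optimality give
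\[
v_i(T')\geq v_i(T_i(\theta))-v_i(T_i(\theta)\setminus T')\geq\theta|T'|.
\]
So $T_i(\theta)$ is $\theta$-supported.
The function $\phi_i$ is continuous and piecewise linear, with slope $-|T_i(\theta)|$ except at finitely many points.
It equals $v_i(S_i)$ at $\theta=0$ and vanishes for $\theta\geq L$.
Therefore
\begin{equation}\label{integral}
\OPT(Y)=\sum_{i\in Y}\int_0^\infty|T_i(\theta)|\,d\theta\leq\int_0^\infty H(\theta)\,d\theta.
\end{equation}

Let $a$ be the first member of $Y$, and fix a level $e$.
Let $G_i$ be the set named by $i\in Y$ in the run $(a,j,e)$, and let $G$ be the union of these sets.
As $Y$ is not $j$-heavy, $|G|<s_e$.
Let $(T_i)_{i\in Y}$ attain $H(\tau/s_e)$.
The set $T_i\setminus G$ is $(\tau/s_e)$-supported and was available to $i$, so $|T_i\setminus G|\leq|G_i|$.
Hence
\[
H(\tau/s_e)\leq|G|+\sum_{i\in Y}|T_i\setminus G|\leq2|G|<2s_e.
\]
It follows that each of the $E$ intervals $[\tau/s_e,2\tau/s_e]$ contributes at most $2\tau$ to the last integral in (\ref{integral}).
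Together they cover $[\tau/s_{E-1},2\tau/s_0]$.
The interval $[0,\tau/s_{E-1}]$ contributes at most $\tau$, because $s_{E-1}\geq m$.
Beyond $2\tau/s_0$ the function $H$ vanishes.
This proves (\ref{light}).

Now let $U$ be a node that contains $k\leq3$ $j$-landmarks.
Starting from its first member, repeatedly cut off the shortest $j$-heavy interval that starts at the current position and lies in $U$.
Stop when there is none.
Let $c$ be the number of pieces cut off.
Each piece, once its last bidder is removed, is empty or not $j$-heavy.
The same is true of the final remainder.
By (\ref{light}) and $L\leq\tau$,
\[
\OPT(U)\leq(c+1)(2E+2)\tau.
\]

Assign to each piece the smallest node that contains it.
This node is $j$-loaded and lies inside $U$.
Different pieces are assigned different nodes: if the node is not a singleton, the piece contains the last member of its left child, and the pieces are disjoint.
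By Lemma \ref{count}, $c\leq4(D+1)^2$, and so $c+1\leq4(D+2)^2$.
Thus
\[
\OPT(U)\leq8(D+2)^2(E+1)\tau<\Gamma\tau=\tau_{j+1}.
\]
Consequently, a node with $\OPT(U)\geq\tau_{j+1}$ contains at least four $j$-landmarks.\hfill$\blacksquare$

\section*{References}

\begingroup
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{4pt}

Aggarwal, G., A. Fiat, A. V. Goldberg, J. D. Hartline, N. Immorlica and M. Sudan (2011). ``Derandomization of auctions,'' \emph{Games and Economic Behavior} 72.

Alon, N., F. Fischer, A. Procaccia and M. Tennenholtz (2011). ``Sum of us: Strategyproof selection from the selectors,'' \emph{Proceedings of TARK}.

Anbalagan, Y., H. Huang, S. Lovett, S. Norin, A. Vetta and H. Wu (2015). ``Large supports are required for well-supported Nash equilibria,'' \emph{Proceedings of APPROX/RANDOM}.

Arribillaga, R. P., J. Mass\'o and A. Neme (2024). ``Obvious strategy-proofness with respect to a partition,'' arXiv preprint.

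Assadi, S., T. Kesselheim and S. Singla (2021). ``Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier,'' \emph{Proceedings of SODA}.

Assadi, S., H. Khandeparkar, R. R. Saxena and S. M. Weinberg (2020). ``Separating the communication complexity of truthful and non-truthful combinatorial auctions,'' \emph{Proceedings of STOC}.

Bartal, Y., R. Gonen and N. Nisan (2003). ``Incentive compatible multi unit combinatorial auctions,'' \emph{Proceedings of TARK}.

Dobzinski, S. (2007). ``Two randomized mechanisms for combinatorial auctions,'' \emph{Proceedings of APPROX/RANDOM}.

Dobzinski, S. (2011). ``An impossibility result for truthful combinatorial auctions with submodular valuations,'' \emph{Proceedings of STOC}.

Dobzinski, S., N. Nisan and M. Schapira (2010). ``Approximation algorithms for combinatorial auctions with complement-free bidders,'' \emph{Mathematics of Operations Research} 35.

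Dobzinski, S., N. Nisan and M. Schapira (2012). ``Truthful randomized mechanisms for combinatorial auctions,'' \emph{Journal of Computer and System Sciences} 78.

Dobzinski, S., S. Ron and J. Vondr\'ak (2022). ``On the hardness of dominant strategy mechanism design,'' \emph{Proceedings of STOC}; arXiv:2206.00334.

Erd\H{o}s, P. (1963). ``On a problem in graph theory,'' \emph{The Mathematical Gazette} 47.

Feige, U. (2009). ``On maximizing welfare when utility functions are subadditive,'' \emph{SIAM Journal on Computing} 39.

Holzman, R. and H. Moulin (2013). ``Impartial nominations for a prize,'' \emph{Econometrica} 81.

Li, S. (2017). ``Obviously strategy-proof mechanisms,'' \emph{American Economic Review} 107.

Linial, N. (1992). ``Locality in distributed graph algorithms,'' \emph{SIAM Journal on Computing} 21.

Qiu, F. V. (2026). ``The hardness of dominant strategy mechanism design, revisited,'' arXiv:2610.06773.

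Qiu, F. V. and S. M. Weinberg (2024). ``Settling the communication complexity of VCG-based mechanisms for all approximation guarantees,'' \emph{Proceedings of STOC}; arXiv:2404.00831.

Rubinstein, A. and S. Singla (2026). ``Improved combinatorial auctions with and without samples,'' arXiv:2610.17517.

Zuckerman, D. (1997). ``Randomness-optimal oblivious sampling,'' \emph{Random Structures and Algorithms} 11.

\endgroup

\end{document}
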